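\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}{Fact}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Periodic points and geometric pressure for rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study how many periodic orbits of a rational map can travel together. We show that at most $Cn$ points of period $n$ can have exponentially close orbits, and that every rational map satisfies Hypothesis H of Przytycki, Rivera-Letelier and Smirnov. It follows that the geometric pressure can always be computed from the multipliers of periodic orbits, which answers a question of Binder, Makarov and Smirnov. The proof uses a nest of first entries to control the pullbacks of small disks, with no restriction on the critical points. As an application, the Lyapunov exponent is zero at Lebesgue almost every point of the Julia set of any polynomial.
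\end{abstract}

\maketitle

\section{Introduction}

The multipliers of periodic orbits are the simplest conformal invariants of a rational map $f$. When $f$ is hyperbolic they determine the pressure of the potential $-t\log|Df|$, and therefore the Hausdorff dimension of the Julia set. For a general rational map this {\it geometric pressure} can be defined through invariant measures, hyperbolic subsets, trees of preimages or conformal measures. Przytycki \cite{P2} and Przytycki, Rivera-Letelier and Smirnov \cite{PRS} proved that these definitions agree for $t\ge0$. Whether the definition through periodic orbits also agrees with them was left open.

The obstacle is that, without expansion, many periodic orbits of the same period might stay close together. They would all count in the periodic sum while producing no entropy. Binder, Makarov and Smirnov \cite{BMS} proved the equality of pressures for polynomials without indifferent cycles and asked about the general case. In \cite{PRS} the equality was proved under the assumption, called Hypothesis H, that such bunches of orbits have subexponential size. This covers topological Collet--Eckmann maps. More recently Przytycki \cite{P5} settled the case of all quadratic polynomials, including those with Cremer points. As far as we know, the question has remained open for polynomials of each higher degree and for rational maps of every degree.

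A second difficulty appears when there are several critical points, because the size of the pullbacks of a small disk is then hard to control. Denker, Przytycki and Urba\'nski \cite{DPU} bounded the diameter of a pullback of order $n$ of a disk of radius $r$ by $L^nr^{\rho}$, where $L$ is a large constant. This gives no information when $r=e^{-an}$ with $a$ small. For unicritical polynomials, subexponential estimates were obtained by Levin, Przytycki and Shen \cite{LPS}. The property needed in general was named {\it weak backward Lyapunov stability} by Przytycki, who asked whether every rational map has it, see \cite{P3,P4}.

We answer both questions for all rational maps. Our argument has some resemblance to the approach of Ji and Ma \cite{JM} to cubic polynomials. They follow the two critical points simultaneously through the twin principal nest of Vargas \cite{V}, so that the return branches have bounded degree, and they work with annuli whose moduli grow linearly. A general rational map has no puzzle, so no theorem of \cite{JM} applies, and we use round disks instead. We cut an orbit at its successive first entries into a nest of disks, and show that each first entry meets each critical point at most once. This gives backward stability. It also surrounds each bunch of period $n$ by an annulus of modulus comparable to $n$, over which $f^n$ has bounded degree. If the bunch were too large, then a translate $f^n+\tau$ would have more attracting fixed points than critical values, which is impossible.

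Closest returns were used for one critical point in \cite{LPS}. To find the translate we use the Wiman--Valiron method in the form due to Macintyre \cite{Mac}, see also \cite{H}.

\subsection{Preliminaries} Throughout, $f$ is a rational map of degree $d\ge2$ with Julia set $J$ and critical set $\Crit$. Put $\mathcal C=\Crit\cap J$, and let $\ell_c$ be the local degree of $f$ at $c$. No point of $\mathcal C$ is periodic, and only finitely many periodic points lie outside $J$, see \cite{M}. The iterate $f^n$ has at most $2dn$ critical values.

Distances, areas, the disks $B(y,r)$ and the norm $|Df|$ refer to the round metric of the unit sphere. After a rotation taking $y$ to $0$, the disk $B(y,r)$ becomes $\{|z|<\tan(r/2)\}$. The theorems of Schwarz and Koebe will be applied to small sets in such charts. We write $\mathbb D$ for the unit disk and fix a Lipschitz constant $L\ge2$ of $f$. The letter $C$ denotes constants which may change from line to line. They never depend on $n$ or on the points considered.

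A {\it chain of order $n$} over a disk $B$ is a sequence $W_0,\dots,W_n=B$ in which $W_j$ is a component of $f^{-1}(W_{j+1})$. Each map $f:W_j\to W_{j+1}$ is proper and onto. We call $W_0$ a {\it pullback of order $n$} of $B$.

\subsection{Geometric pressure} For $t\in\mathbb R$ let
\[
P(t)=\sup_\mu\Big(h_\mu(f)-t\int\log|Df|\,d\mu\Big),
\]
where $\mu$ runs over the ergodic invariant probability measures on $J$. The integral is non-negative by \cite{P1}, so $P(t)$ is finite. Let $\Per_n=\{x\in J:f^n(x)=x\}$. The {\it periodic pressure} is
\[
P_{\rm per}(t)=\limsup_{n\to\infty}\frac1n\log Z_n(t),\qquad Z_n(t)=\sum_{x\in\Per_n}|Df^n(x)|^{-t}.
\]

\begin{definition}
A set $Q$ of fixed points of $f^n$ is an {\it $(n,r)$-bunch} if $\dist(f^j(x),f^j(x'))\le r$ for all $x,x'\in Q$ and $0\le j<n$.
\end{definition}

\subsection{Statement of results} Our main result is the following.

\begin{thm}\label{t:pressure}
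For every rational map of degree at least $2$ and every $t\in\mathbb R$, we have $P_{\rm per}(t)=P(t)$.
\end{thm}

The hyperbolic dimension of $f$ is the first zero of $P$, see \cite{P2,PRS}. Thus it is always given by Bowen's formula in terms of the multipliers. Theorem \ref{t:pressure} rests on the next result, whose second part is Hypothesis H.

\begin{thm}\label{t:bunch}
Let $f$ be a rational map of degree at least $2$.
\begin{itemize}
\item[(1)] For every $a>0$ there is $C>0$ such that, for all $n\ge1$, every $(n,e^{-an})$-bunch has at most $Cn$ points.
\item[(2)] For every $\gamma>0$ there is $r>0$ such that, for all $n\ge1$, every $(n,r)$-bunch has at most $e^{\gamma n}$ points.
\end{itemize}
\end{thm}

For quadratic polynomials a subexponential bound in (1) was proved in \cite{P5}. The linear bound has the optimal order, see Remark \ref{r:sharp}. The geometric estimate behind both theorems is the following.

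\begin{thm}\label{t:back}
Let $D=\prod_{c\in\mathcal C}\ell_c$ and $\theta=1/(dD)$. For every $\varepsilon>0$ there is $C>0$ such that, for all $y\in J$, $r>0$ and $n\ge0$, every pullback $W$ of order $n$ of $B(y,r)$ satisfies
\[
\diam W\le Ce^{\varepsilon n}r^{\theta}.
\]
\end{thm}

In particular, for each $a>0$, the pullbacks of order at most $n$ of the disks $B(y,e^{-an})$, $y\in J$, become uniformly small as $n\to\infty$. This is weak backward Lyapunov stability. We also obtain the following extension of a theorem proved for unicritical polynomials in \cite{LPS}. It has content because Julia sets can have positive area \cite{BC,AL}.

\begin{prop}\label{p:lyap}
For every rational map $f$ of degree at least $2$ and Lebesgue almost every $z\in J$,
\[
\liminf_{n\to\infty}\frac1n\log|Df^n(z)|\ge0 .
\]
If $f$ is a polynomial, then for almost every $z\in J$ the limit exists and equals $0$.
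\end{prop}

Section 2 contains the proof of Theorem \ref{t:back} and the resulting bound on degrees. In section 3 we count the fixed points of $f^n$ in one pullback and prove Theorem \ref{t:bunch}. Theorem \ref{t:pressure} is proved in subsections 4.1 and 4.2, and Proposition \ref{p:lyap} in subsection 4.3.

\section{Backward stability}

In subsections 2.1--2.3 we fix $\varepsilon\in(0,1)$. Constants may depend on $f$ and $\varepsilon$.

\subsection{Model radii} We replace the pullbacks by round disks whose radii obey an explicit recursion. Given $A\ge1$ and a small $\eta>0$, define for $y\in J$ and $s>0$
\[
\begin{array}{lll}
\omega_y(s)=As\max\{s,3\dist(y,c)\}^{\ell_c-1}, & \kappa_y=A^2, & \text{if } y\in B(c,\eta),\ c\in\mathcal C,\\[3pt]
\omega_y(s)=e^{\varepsilon}|Df(y)|\,s, & \kappa_y=e^{2\varepsilon}, & \text{otherwise.}
\end{array}
\]

\begin{lem}\label{l:step}
There is $A=A(f)$ such that for every sufficiently small $\eta>0$ there is $\delta\in(0,\eta)$ with the following properties. For $y\in J$ and $0<s\le\delta$,
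\begin{itemize}
\item[(1)] $f(B(y,s))\subset B(f(y),\omega_y(s))$ and $\omega_y(s)\ge e^\varepsilon|Df(y)|s$;
\item[(2)] the component of $f^{-1}(B(f(y),\omega_y(s)/\kappa_y))$ containing $y$ lies in $B(y,s)$.
\end{itemize}
\end{lem}

\begin{proof}
Near $c\in\mathcal C$ the map has the form $w\mapsto w^\ell$ in conformal coordinates, which change distances by bounded factors. So (1) holds there when $A$ is large. For (2) we work in these coordinates. Choose $s'\in[s/2,s)$ such that the circle $|w-y|=s'$ has distance at least $s/(8\ell)$ from each point $\zeta y$ with $\zeta^\ell=1$. This excludes a set of radii of length at most $s/4$. On that circle, for $\zeta\ne1$,
\[
|w-\zeta y|\ge\max\{s/(8\ell),\,|\zeta-1||y|-s\}\ge\max\{s,|y|\}/C_\ell .
\]
Hence $|w^\ell-y^\ell|\ge s\max\{s,|y|\}^{\ell-1}/C_\ell'$ on the circle. This gives (2), with $A$ depending only on $f$.

On the compact set of points $y\in J$ outside the disks $B(c,\eta)$, the derivative does not vanish. If $\delta$ is small and $0<\dist(w,y)\le\delta$, the ratio $\dist(f(w),f(y))/\dist(w,y)$ therefore lies between $e^{-\varepsilon}|Df(y)|$ and $e^{\varepsilon}|Df(y)|$. Both claims follow.
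\end{proof}

As $\eta\to0$, the minimal return time of $B(c,\eta)$ to itself tends to infinity for each $c\in\mathcal C$. We may thus fix $\eta<1$, and then $\delta$, so that every orbit $y_j=f^j(y_0)$ in $J$ satisfies
\begin{equation}\label{e:kappa}
\kappa_{y_0}\cdots\kappa_{y_{n-1}}\le A^{4d}e^{3\varepsilon n}.
\end{equation}

Each $\omega_y$ is an increasing homeomorphism of $(0,\infty)$, and $\omega_y(s)/s$ is non-decreasing. Along an orbit in $J$ put
\[
\psi_y(r)=\min\{\delta,\omega_y^{-1}(r)\},\qquad \Psi_{j,k}=\psi_{y_j}\circ\dots\circ\psi_{y_{k-1}},\qquad\Psi_{k,k}={\rm id}.
\]
These functions are non-decreasing, and
\begin{equation}\label{e:sub}
\Psi_{j,k}(ur)\le u\Psi_{j,k}(r)\quad\text{for }u\ge1 .
\end{equation}
Let $r\le\delta$ and $r_j=\Psi_{j,k}(r)$. By Lemma \ref{l:step}, $f$ maps $B(y_j,r_j)$ into $B(y_{j+1},r_{j+1})$. It follows that
\begin{equation}\label{e:nonest}
r_i<r_j+\dist(y_i,y_j)\quad\text{for }0\le i<j\le k .
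\end{equation}
Otherwise $f^{j-i}$ would map $B(y_i,r_i)$ into itself, and $y_i\notin J$ by Montel's theorem.

\subsection{First entry} The domains along a first entry into a puzzle piece are pairwise disjoint, so they contain each critical point at most once. The model disks have the same property after they are shrunk by a factor $3$.

\begin{lem}\label{l:entry}
There is $K_0\ge1$ such that the following holds for every orbit in $J$. If $0<r'\le r\le\delta$ and $\dist(y_j,y_k)\ge r$ for all $0\le j<k$, then
\[
\Psi_{0,k}(r')\le K_0\,(r'/r)^{1/D}\,\Psi_{0,k}(r).
\]
\end{lem}

\begin{proof}
Write $r_j=\Psi_{j,k}(r)$ and $r_j'=\Psi_{j,k}(r')$. Let $i<j\le k$. If $y_i\in B(y_j,r_j)$, then $y_{i+k-j}\in B(y_k,r)$, contrary to the assumption. Hence $r_j\le\dist(y_i,y_j)$. Together with \eqref{e:nonest} this gives $r_i+r_j<3\dist(y_i,y_j)$. So the disks $B(y_j,r_j/3)$, $0\le j\le k$, are pairwise disjoint.

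By comparing areas, the number of $j$ with $r_j=\delta$ is at most a constant $N_0$. Set $e_j=\ell_c$ if $B(y_j,r_j/3)$ contains a point $c\in\mathcal C$, and $e_j=1$ otherwise. By disjointness $\prod_je_j\le D$. By the definition of $\omega$, the function $\omega_{y_j}(s)/s^{e_j}$ is non-increasing on $(0,r_j]$.

Choose $M_0\ge1$ with $M_0\,\omega_y(\delta)\ge\delta$ for all $y\in J$. Let $j<k$. We always have $r'_{j+1}\ge\omega_{y_j}(r'_j)$. If $r_j<\delta$, then $r_{j+1}=\omega_{y_j}(r_j)$, so
\[
r_{j+1}/r'_{j+1}\le(r_j/r_j')^{e_j}.
\]
If $r_j=\delta$, then $r_{j+1}\le\delta\le M_0\,\omega_{y_j}(r_j)$, and the same inequality holds with an extra factor $M_0$. By induction $r/r'\le(M_0^{N_0}r_0/r_0')^D$. Take $K_0=M_0^{N_0}$.
\end{proof}

\subsection{Nest of first entries} An arbitrary orbit is now cut into first entries.

\begin{lem}\label{l:nest}
For every orbit in $J$, every $n\ge0$ and $0<r\le\delta$, we have $\Psi_{0,n}(r)\le Ce^{\varepsilon n}r^\theta$.
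\end{lem}

\begin{proof}
Fix $m$ with $(6K_0)^{1/m}\le e^\varepsilon$. Let $\Pi$ be the finite set of periodic points in $J$ of period at most $m$. Choose $\eta_1>0$ with two properties. If $y$ is within $\eta_1$ of $p\in\Pi$, then $|Df(y)|\ge e^{-\varepsilon}|Df(p)|$. If in addition $f(y)$ is within $\eta_1$ of $p'\in\Pi$, then $p'=f(p)$. By compactness there is $r_*\in(0,\delta]$ such that
\[
f^j(B(y,r_*))\cap B(y,r_*)=\emptyset\quad\text{for }1\le j\le m,\ y\in J,\ \dist(y,\Pi)\ge\eta_1 .
\]

\noindent{\it Case i: $\dist(y_n,\Pi)\ge\eta_1$.} We prove the stronger bound
\begin{equation}\label{e:case1}
\Psi_{0,n}(r)\le Ce^{\varepsilon n}r^{1/D}.
\end{equation}
Since the left side is at most $\delta$, we may assume $r<r_*$. Put $s_0=r_*$. As long as $s_{i-1}>r$, let $k_i\ge0$ be the first time at which the orbit lies in $B(y_n,s_{i-1})$, and put
\[
s_i=\max\{r,\dist(y_{k_i},y_n)\}.
\]
This gives times $k_1<\dots<k_q\le n$ and radii $s_0>\dots>s_q=r$. All the points $y_{k_i}$ lie in $B(y_n,r_*)$, so $q\le1+n/m$. Put $k_{q+1}=n$.

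We claim that for $1\le i\le q$,
\[
\Psi_{0,k_i}(s_i)\le2K_0\,(s_i/s_{i-1})^{1/D}\,\Psi_{0,k_i}(s_{i-1}).
\]
If $s_i\ge s_{i-1}/2$, this follows from monotonicity. Otherwise $\dist(y_j,y_{k_i})\ge s_{i-1}/2$ for all $j<k_i$, and we apply Lemma \ref{l:entry} to the radii $s_i$ and $s_{i-1}/2$.

Next, both $y_{k_i}$ and $y_{k_{i+1}}$ are within $s_i$ of $y_n$. By \eqref{e:nonest}, $\Psi_{k_i,k_{i+1}}(s_i)\le3s_i$. By \eqref{e:sub},
\[
\Psi_{0,k_{i+1}}(s_i)\le3\Psi_{0,k_i}(s_i).
\]
Combining these inequalities for $i=1,\dots,q$ gives $\Psi_{0,n}(r)\le(6K_0)^q(r/r_*)^{1/D}\delta$. This proves \eqref{e:case1}.

\noindent{\it Case ii: $\dist(y_n,\Pi)<\eta_1$.} Let $k\ge0$ be minimal such that $\dist(y_j,\Pi)<\eta_1$ for $k\le j\le n$. This part of the orbit follows one cycle in $\Pi$. The cycle is not attracting, so the products of $|Df|$ along it are bounded below. By Lemma \ref{l:step} (1),
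\[
\Psi_{k,n}(r)\le r\prod_{j=k}^{n-1}\big(e^\varepsilon|Df(y_j)|\big)^{-1}\le Cr .
\]
If $k=0$ we are done. Otherwise note that $\omega_y(s)\ge s^d/C$ for all $y\in J$ and $s\le\delta$. Hence $\Psi_{k-1,n}(r)\le Cr^{1/d}$. Now apply \eqref{e:case1} to $y_0,\dots,y_{k-1}$ and the radius $\Psi_{k-1,n}(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:back}]
Let $W=W_0,\dots,W_n$ be the chain over $B(y,r)$. Choose an orbit $y_j\in W_j$ with $y_n=y$. It lies in $J$. For $r\le\delta$ put
\[
r_j=\Psi_{j,n}(r),\qquad R_j=\kappa_{y_j}\cdots\kappa_{y_{n-1}}\,r_j .
\]
By \eqref{e:kappa} and Lemma \ref{l:nest}, there is $C_1\ge1$ with $R_j\le C_1e^{4\varepsilon n}r^\theta$ for all $j$.

Suppose that $C_1e^{4\varepsilon n}r^\theta<\delta$. Then $r<\delta$ and $r_j\le R_j<\delta$, so $\omega_{y_j}(r_j)=r_{j+1}$. Since $\omega_{y_j}(s)/s$ is non-decreasing,
\[
\frac{\omega_{y_j}(R_j)}{\kappa_{y_j}}\ge\frac{R_j}{r_j}\cdot\frac{r_{j+1}}{\kappa_{y_j}}=R_{j+1}.
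\]
Lemma \ref{l:step} (2) and downward induction give $W_j\subset B(y_j,R_j)$. Thus $\diam W\le2C_1e^{4\varepsilon n}r^\theta$. If instead $C_1e^{4\varepsilon n}r^\theta\ge\delta$, then $\diam W\le\pi\le(\pi C_1/\delta)e^{4\varepsilon n}r^\theta$. As $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\subsection{Bounded degree} The following lemma is due to Przytycki \cite{P1}. We recall its short proof.

\begin{lem}\label{l:rec}
There are $\rho_0\in(0,1)$ and $C_0>0$, depending only on $f$, such that for $x\in J$, $0<\rho\le\rho_0$ and $n\ge1$,
\[
\#\{0\le j\le n:\dist(f^j(x),\Crit)\le\rho\}\le C_0\Big(1+\frac n{\log(1/\rho)}\Big).
\]
\end{lem}

\begin{proof}
For small $\rho$ only critical points $c\in\mathcal C$ matter. Suppose that $z$ and $f^k(z)$ are within $\rho$ of $c$, with $k\ge1$. The set $f^k(B(c,2\rho))$ has diameter at most $CL^k\rho^2$. It is not contained in $B(c,2\rho)$, since $c\in J$. Hence $CL^k\rho\ge1$. For small $\rho$ this gives $k\ge\log(1/\rho)/(2\log L)$, and the lemma follows.
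\end{proof}

\begin{cor}\label{c:deg}
Let $a>0$ and $b=\theta a/2$. There is $N=N(f,a)$ such that for all large $n$, all $y\in J$ and $r\le e^{-an}$, every chain $W_0,\dots,W_n$ over $B(y,r)$ has the following properties:
\begin{itemize}
\item[(1)] each $W_j$ is simply connected and $\diam W_j\le e^{-bn}$;
\item[(2)] $f^n:W_0\to B(y,r)$ has degree at most $N$;
\item[(3)] for $0<s<1$, the set $W_0\cap f^{-n}(B(y,sr))$ is covered by at most $N$ sets of the form $\varphi(\{|\zeta|\le s^{1/N}\})$, where $\varphi:\mathbb D\to W_0$ is a conformal isomorphism.
\end{itemize}
\end{cor}

\begin{proof}
The bound on the diameters is Theorem \ref{t:back} with $\varepsilon=\theta a/4$. Suppose that $W_{j+1}$ is simply connected. Let $G$ be the small domain bounded by a Jordan curve in $W_j$. The open set $f(G)$ is small and its boundary lies in $W_{j+1}$. The complement of $W_{j+1}$ is connected and is not contained in $f(G)$, so it is disjoint from $f(G)$. Thus $G\subset W_j$, and (1) follows by downward induction.

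The map $f:W_j\to W_{j+1}$ has degree at most $d$, and it has degree one unless $W_j$ meets $\Crit$. Apply Lemma \ref{l:rec} with $\rho=e^{-bn}$ to a point of $W_0\cap J$. It shows that only boundedly many $W_j$ meet $\Crit$. This gives (2).

If $W_0$ and $B(y,r)$ are identified with $\mathbb D$, with $y$ corresponding to $0$, then $f^n$ becomes a Blaschke product with at most $N$ factors. The disk $B(y,sr)$ corresponds to a subset of $\{|z|<s\}$. Where the product has modulus less than $s$, one of the factors has modulus at most $s^{1/N}$. Each factor is an automorphism of $\mathbb D$, so (3) follows.
\end{proof}

\section{Bunches of periodic points}

Theorem \ref{t:bunch} will be deduced from the following estimate for a single pullback.

\begin{prop}\label{p:local}
For every $a>0$ there is $C>0$ such that for all large $n$, all $y\in J$ and $r\le e^{-an}$, every pullback of order $n$ of $B(y,r)$ contains at most $Cn$ fixed points of $f^n$.
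\end{prop}

\begin{proof}[Proof of Theorem \ref{t:bunch}]
Removing the periodic points outside $J$ changes the size of a bunch by a bounded amount. So let $Q\subset J$ be an $(n,r)$-bunch, with $r$ small and $n$ large, and fix $x\in Q$. Let $a>0$ and $b=\theta a/2$. We can cover $Q$ by at most $C\max\{1,re^{an}\}^2$ disks $B=B(y,e^{-an})$ with $y\in Q$.

Fix one such disk. For $x'\in Q\cap B$ consider the chain over $B$ with $f^j(x')\in W_j$. By Corollary \ref{c:deg},
\begin{equation}\label{e:tube}
W_j\subset B(f^j(x),s)\quad\text{for }0\le j<n,\qquad\text{where }s=2(r+e^{-bn}).
\end{equation}
By the local normal form at critical points and compactness, there is $K_1=K_1(f)$ such that, for small $s$, the map $f$ is injective on $B(z,s)$ whenever $\dist(z,\Crit)>K_1s$. Let $k$ be the number of $0\le j<n$ with $\dist(f^j(x),\Crit)\le K_1s$. Given $W_{j+1}$, there are at most $d$ choices of $W_j$. If $f$ is injective on $B(f^j(x),s)$, at most one of them satisfies \eqref{e:tube}. So at most $d^k$ chains occur. Proposition \ref{p:local} and Lemma \ref{l:rec} give
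\[
\#Q\le Cn\max\{1,re^{an}\}^2\,d^k,\qquad k\le C_0\Big(1+\frac n{\log(1/(K_1s))}\Big).
\]

If $r=e^{-an}$, then $k$ is bounded. This proves (1), since finitely many values of $n$ can be absorbed in the constant.

For (2), take $a=\gamma/4$ and fix $r$ so small that $C_0\log d\le(\gamma/4)\log(1/(4K_1r))$. For large $n$ we have $s\le4r$, so $\#Q\le Cne^{3\gamma n/4}$. Hence there is $n_1$ such that all $(n,r)$-bunches with $n\ge n_1$ have at most $e^{\gamma n}$ points. Finally decrease $r$ so that, for $n<n_1$, distinct fixed points of $f^n$ are more than $r$ apart.
\end{proof}

\subsection{Functions with many zeros} A holomorphic function with many zeros grows quickly, and near a suitable point of maximum modulus it behaves like a high power. We use this to find one value which is taken many times with a prescribed direction of the derivative.

\begin{lem}\label{l:wv}
Let $N,V\ge1$ be integers and $H\ge22N$. Let $\xi\not\equiv0$ be holomorphic in $\mathbb D$, and let $w$ be a non-constant rational function of degree at most $N$ without poles in $\mathbb D$. Suppose that for every $\tau\in\mathbb C$ there are at most $V$ points $\zeta\in\mathbb D$ with
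\begin{equation}\label{e:good}
\xi(\zeta)=\tau,\qquad w'(\zeta)\ne0,\qquad\re\frac{\xi'(\zeta)}{w'(\zeta)}>0 .
\end{equation}
Then $\xi$ has at most $10^6N(V+V^2/H)$ zeros in $\{|\zeta|\le e^{-H}\}$.
\end{lem}

\begin{proof}
Let $M$ be the number of these zeros. For $\re s<0$ put
\[
G(s)=\xi(e^s),\qquad Y(s)=e^sw'(e^s),\qquad m(\sigma)=\log\max_{\re s=\sigma}|G(s)| .
\]
By the three circles theorem $m$ is convex. Let $\nu(\sigma)$ be its right derivative. In the disk of radius $e^{-H+2}$, the Blaschke factor of each of the $M$ zeros has modulus at most $2e^{-2}/(1-e^{-4})<e^{-1}$ on $\{|\zeta|\le e^{-H}\}$. Therefore $m(-H+2)-m(-H)\ge M$, and
\begin{equation}\label{e:slope}
\nu(\sigma)\ge M/2\quad\text{for }\sigma\ge-H+2 .
\end{equation}

The function $w'$ has at most $4N$ zeros and poles $\alpha$ in $\mathbb C$, counted with multiplicity. Since $H\ge22N$, there is a closed interval $I\subset[-H+2,-1]$ of length $H/(10N)$ whose distance from every $\log|\alpha|$ is at least $1$. If $\log|\zeta|\in I$, then $|\zeta/(\zeta-\alpha)|\le2$ for each $\alpha$. Thus
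\begin{equation}\label{e:Y}
Y(s)\ne0\quad\text{and}\quad|Y'(s)/Y(s)|\le9N\qquad\text{for }\re s\in I .
\end{equation}

Let $\sigma_0$ be the left endpoint of $I$ and put $T=200V$. We shall prove that
\begin{equation}\label{e:goal}
\nu(\sigma_0)\le5NT+10NT(T+1)/H .
\end{equation}
Together with \eqref{e:slope} this gives the lemma. Assume that \eqref{e:goal} fails.

\smallskip
\noindent{\it Step 1: an interval of regular growth.} Define $\sigma_{k+1}=\sigma_k+T/\nu(\sigma_k)$, and continue as long as $\nu(\sigma_{k+1})>(1+1/T)\nu(\sigma_k)$. The sum of the steps is at most $T(T+1)/\nu(\sigma_0)<H/(10N)$, so all these points lie in $I$. As $\nu$ is bounded on $I$, the process stops. We obtain $\sigma\in I$ such that, with $\nu_*=\nu(\sigma)$ and $h=T/(2\nu_*)$,
\[
[\sigma,\sigma+2h]\subset I,\qquad\nu_*\le\nu\le(1+1/T)\nu_*\quad\text{on }[\sigma,\sigma+2h].
\]
Since $\nu_*\ge5NT$, we have $h\le1/(10N)$.

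\smallskip
\noindent{\it Step 2: comparison with an exponential.} Choose $s_*$ with $\re s_*=\sigma+h$ and $\log|G(s_*)|=m(\sigma+h)$. Put
\[
E(u)=e^{-\nu_*u}\,G(s_*+u)/G(s_*),\qquad|u|<h .
\]
Then $E(0)=1$ and
\[
\log|E(u)|\le m(\sigma+h+\re u)-m(\sigma+h)-\nu_*\re u\le h\nu_*/T=1/2 .
\]
So $|E|\le2$. For $|u|\le h/10$, the estimates of Schwarz and Cauchy give $|E-1|\le3/10$ and $|E'|\le20/(9h)$. Hence $|E'/E|\le4/h=8\nu_*/T\le\nu_*/25$ there. On this smaller disk we can write
\[
G(s_*+u)=G(s_*)e^{\Theta(u)},\qquad\Theta(0)=0,\qquad|\Theta'-\nu_*|\le\nu_*/25 .
\]
By Rouch\'e's theorem, $\Theta$ takes in $\{|u|<h/10\}$ every value of modulus less than $\frac{24}{25}\cdot\frac{\nu_*h}{10}$. This number is larger than $T/25=8V$.

\smallskip
\noindent{\it Step 3: the choice of $\tau$.} Let $\tau$ have the modulus of $G(s_*)$ and the argument of $Y(s_*)$. There are at least $2V$ numbers $\vartheta\in(-8V,8V)$ with $G(s_*)e^{i\vartheta}=\tau$. By Step 2 there are at least $2V$ points $u$ with $|u|<h/10$ and $G(s_*+u)=\tau$. The corresponding points $\zeta=e^{s_*+u}$ are distinct, because $h<1$. At each of them
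\[
\frac{\xi'(\zeta)}{w'(\zeta)}=\frac{G'(s_*+u)}{Y(s_*+u)}=\frac{\tau}{Y(s_*)}\cdot\Theta'(u)\cdot\frac{Y(s_*)}{Y(s_*+u)} .
\]
The first factor is positive. The second has argument of absolute value less than $1/10$. So has the third, by \eqref{e:Y} and $h\le1/(10N)$. Thus at least $2V$ points satisfy \eqref{e:good}, a contradiction.
\end{proof}

\subsection{Counting fixed points} The hypothesis of Lemma \ref{l:wv} will come from the following classical theorem of Fatou, see \cite[Theorem 8.6]{M}.

\begin{fact}\label{f:fatou}
For a rational map of degree at least $2$, the immediate basin of each attracting fixed point contains a critical point, and hence a critical value. In particular, the number of attracting fixed points is at most the number of distinct critical values.
\end{fact}

\begin{proof}[Proof of Proposition \ref{p:local}]
Let $U$ be the given pullback, and assume that it contains a fixed point of $f^n$. Let $W\supset U$ be the pullback of order $n$ of $B(y,e^{-an/2})$. We apply Corollary \ref{c:deg} with $a/2$ in place of $a$. The domain $W$ is small, and it meets $B(y,r)$. Conjugating by a rotation, we may assume that $y=0$ and that $W$ is a bounded domain in $\mathbb C$.

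By Corollary \ref{c:deg} (3) with $s=e^{-an/2}$, the set $U$ is covered by at most $N$ sets
\[
\varphi(\{|\zeta|\le e^{-H}\}),\qquad H=\frac{an}{2N},
\]
where $\varphi:\mathbb D\to W$ is a conformal isomorphism. Fix one of them and put
\[
w=f^n\circ\varphi,\qquad\xi=\varphi-w .
\]
Then $w$ is a constant multiple of a Blaschke product of degree at most $N$. The zeros of $\xi$ correspond to the fixed points of $f^n$ in $W$, and $\xi\not\equiv0$.

Let $\tau\in\mathbb C$, let $\zeta$ satisfy \eqref{e:good}, and put $z=\varphi(\zeta)$. Then
\[
f^n(z)+\tau=z,\qquad\re\frac1{(f^n)'(z)}=1+\re\frac{\xi'(\zeta)}{w'(\zeta)}>1 .
\]
So $z$ is an attracting fixed point of the rational map $f^n+\tau$. This map has as many critical values as $f^n$, hence at most $V=2dn$. By Fact \ref{f:fatou}, at most $V$ points satisfy \eqref{e:good}.

For large $n$ we have $H\ge22N$, and Lemma \ref{l:wv} applies. The number of fixed points of $f^n$ in $U$ is therefore at most
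\[
10^6N^2\Big(2dn+\frac{8Nd^2n}{a}\Big).\qedhere
\]
\end{proof}

\begin{cor}
Let $O$ be a cycle of $f$ and $a>0$. The number of cycles of minimal period $n$ contained in the $e^{-an}$-neighborhood of $O$ is bounded independently of $n$.
\end{cor}

\begin{proof}
For large $n$ these cycles follow $O$. Their points near a given point of $O$ form an $(n,2e^{-an})$-bunch. By Theorem \ref{t:bunch} (1) the cycles have at most $Cn$ points in total.
\end{proof}

For a Cremer fixed point of a quadratic polynomial this is known, with the bound $1$ for large $n$, see \cite{P5}.

\begin{remark}\label{r:sharp}
Cremer's classical argument shows that $Cn$ cannot be replaced by $o(n)$ in Theorem \ref{t:bunch} (1). Let $f(z)=\lambda z+z^2$. For a Baire generic $\lambda$ in the unit circle, $0<|\lambda^q-1|\le\exp(-q^22^q)$ for infinitely many primes $q$. The product of the $2^q-1$ non-zero roots of $f^q(z)-z$ has modulus $|\lambda^q-1|$, so one of them has modulus at most $e^{-q^2}$. For large $q$ its orbit consists of $q$ points, all of modulus at most $2^qe^{-q^2}$.
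\end{remark}

\section{Equality of pressures}

One inequality in Theorem \ref{t:pressure} is known. An {\it expanding repeller} is a compact, forward invariant, isolated subset of $J$ on which $f$ is uniformly expanding.

\begin{fact}\label{f:hyp}
For every $t\in\mathbb R$, the number $P(t)$ is the supremum of the topological pressures of $-t\log|Df|$ on the expanding repellers of $f$.
\end{fact}

For $t\ge0$ this is part of the main theorem of \cite{PRS}. For $t<0$ we have $P(t)\ge\log d$, so by Ruelle's inequality only measures with positive exponent matter. The statement then follows from Katok's approximation of such measures by expanding repellers, see \cite[Section 11.6]{PU}. The other inequality is the content of the next proposition.

\begin{prop}\label{p:upper}
For all $t\in\mathbb R$ and $a>0$ there is $C>0$ such that $Z_n(t)\le n^Ce^{2an}e^{nP(t)}$ for all large $n$.
\end{prop}

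\begin{proof}[Proof of Theorem \ref{t:pressure}]
On an expanding repeller the pressure is the upper exponential growth rate of the periodic sums. These sums are at most $Z_n(t)$, so $P(t)\le P_{\rm per}(t)$ by Fact \ref{f:hyp}. Proposition \ref{p:upper} gives $P_{\rm per}(t)\le P(t)+2a$ for every $a>0$.
\end{proof}

For $t\ge0$ the passage from Hypothesis H to the equality of pressures is due to \cite{PRS}. We give a direct proof for all $t$, which Theorem \ref{t:back} makes short.

Fix $t$ and $a$, let $n$ be large, and put $r=e^{-an}$ and $b=\theta a/2$. For $x\in\Per_n$ write $\lambda(x)=|Df^n(x)|$. The invariant measure on the orbit of $x$ shows that
\begin{equation}\label{e:one}
\lambda(x)^{-t}\le e^{nP(t)} .
\end{equation}
Call $x\in\Per_n$ {\it regular} if $f^n$ is univalent on the pullback of order $n$ of $B(x,r)$ which contains $x$. Let $\mathcal R_n$ be the set of regular points. Call an orbit in $\Per_n$ {\it singular} if it contains no regular point, and let $\mathcal S_n$ be the union of the singular orbits.

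\subsection{Regular points} We group the regular points into horseshoes.

\begin{lem}\label{l:reg}
We have $\sum_{x\in\mathcal R_n}\lambda(x)^{-t}\le Cne^{2an}e^{nP(t)}$.
\end{lem}

\begin{proof}
Cover $J$ by at most $Cr^{-2}$ disks $B(z,r/20)$ with $z\in J$. Fix one of them and put $B=B(z,r/2)$. For each $x\in\mathcal R_n\cap B(z,r/20)$ we have $B\subset B(x,r)$. So there is a univalent branch $g_x$ of $f^{-n}$ on $B$ which fixes $x$. Its image is small by Corollary \ref{c:deg}. By Koebe's theorem there is an absolute constant $K\ge1$ with
\begin{equation}\label{e:koebe}
K^{-1}\le\lambda(x)|Dg_x|\le K\quad\text{on }\overline{B(z,r/4)} .
\end{equation}

Let $\mathcal G$ be the set of branches obtained in this way. Distinct branches have disjoint images. By Proposition \ref{p:local}, each $g\in\mathcal G$ comes from at most $Cn$ points $x$. Among them choose a point $x_g$ with the largest value of $\lambda(x)^{-t}$. It suffices to prove that
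\[
\sum_{g\in\mathcal G}\lambda(x_g)^{-t}\le Ce^{nP(t)} .
\]

If $\lambda(x_g)\le10K$, then by the one-quarter theorem $g(B)$ contains $B(x_g,cr)$, where $c\in(0,1)$ is an absolute constant. These disks are disjoint and their centers lie in $B(z,r/20)$. So there are boundedly many such branches, and \eqref{e:one} bounds their contribution.

Let $\mathcal G'$ be the set of the remaining branches. We may assume that it is not empty. Put $S=\sum_{g\in\mathcal G'}\lambda(x_g)^{-t}$. By \eqref{e:koebe}, each $g\in\mathcal G'$ is a contraction of $\overline{B(z,r/4)}$ into $B(z,r/10)$. The limit set $\Lambda$ of these contractions lies in $J$, since repelling periodic points are dense in it. The map $f^n|\Lambda$ is conjugate to the full shift on $\mathcal G'$. Let $\mu_0$ be the Bernoulli measure on $\Lambda$ with weights $p_g=\lambda(x_g)^{-t}/S$. By \eqref{e:koebe},
\begin{align*}
h_{\mu_0}(f^n)-t\int\log|Df^n|\,d\mu_0&\ge\sum_{g\in\mathcal G'}p_g\big(-\log p_g-t\log\lambda(x_g)\big)-|t|\log K\\
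&=\log S-|t|\log K .
\end{align*}
The measure $\mu=\frac1n\sum_{j<n}f^j_*\mu_0$ is invariant and ergodic under $f$. The left side above equals $n(h_\mu(f)-t\int\log|Df|\,d\mu)$, so it is at most $nP(t)$. Hence $S\le K^{|t|}e^{nP(t)}$.
\end{proof}

\subsection{Singular orbits} A singular orbit follows a bounded number of pieces of critical orbits, so there are few of them.

\begin{lem}\label{l:sing}
There is $C>0$ such that $\#\mathcal S_n\le n^C$ for all large $n$.
\end{lem}

\begin{proof}
Let $x\in\mathcal S_n$, and extend $x_j=f^j(x)$ periodically to all $j\in\mathbb Z$. For every $j$, consider the chain over $B(x_j,r)$ along $x_{j-n},\dots,x_j$. Its domains are simply connected and $x_j$ is not regular. So for some $1\le k\le n$ the domain containing $x_{j-k}$ contains a critical point $c$. By Corollary \ref{c:deg},
\begin{equation}\label{e:follow}
\dist(x_{j-k+i},f^i(c))\le e^{-bn}\quad\text{for }0\le i\le k .
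\end{equation}

Apply this at $j_0=n$ to get a pair $(c_1,k_1)$. Apply it again at $j_1=j_0-k_1$ to get $(c_2,k_2)$, and continue until $j_q\le0$. The times $j_1,\dots,j_{q-1}$ lie in $(0,n)$, and at each of them the orbit is within $e^{-bn}$ of $\Crit$. By Lemma \ref{l:rec}, $q$ is at most a constant $q_0=q_0(f,a)$.

The list $(c_1,k_1),\dots,(c_q,k_q)$ thus takes at most $q_0(2dn)^{q_0}$ values. By \eqref{e:follow}, the points of $\mathcal S_n$ with a given list form an $(n,2e^{-bn})$-bunch. By Theorem \ref{t:bunch} (1), applied with the exponent $b/2$, there are at most $Cn$ of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:upper}]
The function $\lambda$ is constant on each orbit, and an orbit in $\Per_n$ has at most $n$ points. By \eqref{e:one},
\[
Z_n(t)\le n\sum_{x\in\mathcal R_n}\lambda(x)^{-t}+\#\mathcal S_n\cdot e^{nP(t)} .
\]
Now apply Lemmas \ref{l:reg} and \ref{l:sing}.
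\end{proof}

\subsection{Lyapunov exponents} For the last assertion of Proposition \ref{p:lyap} we need the following result of \cite{LPS}.

\begin{fact}\label{f:lps}
Let $f$ be a polynomial of degree at least $2$ and let $z\in J$. If $\limsup_n\frac1n\log|Df^n(z)|>0$, then $z$ is not a Lebesgue density point of $J$.
\end{fact}

\begin{proof}[Proof of Proposition \ref{p:lyap}]
Fix $a>0$ and put $r=e^{-an}$. Let $X_n$ be the set of $z\in J$ such that $B(f^n(z),r^2)$ contains a critical value of $f^n$. Then $f^n(X_n)$ is covered by at most $2dn$ disks $B(y,2r^2)$ with $y\in J$.

Fix such a point $y$, and let $W$ be a pullback of order $n$ of $B(y,r)$. For large $n$, Corollary \ref{c:deg} (3) with $s=2r$ and Koebe's theorem give
\[
\area\big(W\cap f^{-n}(B(y,2r^2))\big)\le Cr^{2/N}\area(W).
\]
The pullbacks $W$ are pairwise disjoint. Summing over $W$ and $y$, we obtain $\area(X_n)\le Cne^{-2an/N}$. By the Borel--Cantelli lemma, almost every $z\in J$ belongs to only finitely many $X_n$.

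If $z\in J\setminus X_n$, there is a univalent branch of $f^{-n}$ on $B(f^n(z),r^2)$ which sends $f^n(z)$ to $z$. For large $n$ its image is small, by Corollary \ref{c:deg}. The Schwarz lemma gives $|Df^n(z)|\ge e^{-2an}/C$. So the lower exponent is at least $-2a$ almost everywhere on $J$. Letting $a\to0$ along a sequence proves the first assertion. The second follows from Fact \ref{f:lps} and the Lebesgue density theorem.
\end{proof}

\end{document}
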